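\documentclass{amsart}

\usepackage{amssymb, amsthm, mathrsfs}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Order}{\mathcal{O}}
\newcommand{\Gm}{\mathbf{G}_{m}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\HH}{\mathscr{H}}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\divisor}{div}

\title[Zero-cycles on products of $p$-adic curves]
{Zero-cycles on products of $p$-adic curves with potentially ordinary reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Colliot-Th\'el\`ene conjectured that the Albanese kernel of a smooth projective
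variety over a $p$-adic field is the direct sum of a finite group and a
divisible group. We prove this for products of any number of curves whose
Jacobians have potentially ordinary reduction, toric parts being allowed.
The extension over which the reduction becomes semistable may be arbitrarily
wildly ramified, and the curves need not have rational points.
\end{abstract}

\maketitle

\tableofcontents


\section{Introduction}

Let $k$ be a finite extension of $\Q_{p}$ and $X$ a smooth projective
geometrically connected variety over $k$. Denote by $F^{2}(X)$ the kernel of
the Albanese map on the degree zero part of $\CH_{0}(X)$. A conjecture of
Colliot-Th\'el\`ene \cite{CT95}, in the form given in
\cite[Conjecture 3.5.4]{RS00}, predicts that $F^{2}(X)$ is the direct sum of a
finite group and a divisible group. The prime-to-$p$ part is known by the work
of Saito and Sato \cite{SS10} together with Gabber's alterations; see
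\cite{CT11}. Raskind and Spiess \cite{RS00} proved the conjecture for products
of curves with rational points whose Jacobians have \emph{split semi-ordinary
reduction}. This means that the identity component of the special fiber of the
N\'eron model is an extension of an ordinary abelian variety by a split torus.
Gazaki and Leal \cite{GL22} treated products of elliptic curves with one
supersingular factor. Gazaki and Rathore \cite{GR25} proved a descent theorem
for the conjecture along generically finite maps of surfaces.

We call an abelian variety over $k$ \emph{potentially ordinary} if it acquires
split semi-ordinary reduction over some finite extension $E$ of $k$. For a
product of curves with potentially ordinary Jacobians, the theorem of Raskind
and Spiess and a norm argument show that $F^{2}(X)$ is divisible up to a group
of finite exponent. If $p$ divides $[E : k]$, they do not show that this group
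is finite. We prove that it is.

\begin{Thm} \label{thm: curves}
Let $C_{1}, \dots, C_{r}$ be smooth projective geometrically connected curves
over $k$ with potentially ordinary Jacobians, and let
$X = C_{1} \times \dots \times C_{r}$. Then $F^{2}(X)$ is the direct sum of a
finite group and a divisible group, and $\CH_{0}(X) / n$ is finite for every
$n \ge 1$.
\end{Thm}

There is a parallel statement for the $K$-groups of Somekawa \cite{Som90}.

\begin{Thm} \label{thm: Somekawa}
Let $A_{1}, \dots, A_{r}$ be potentially ordinary abelian varieties over $k$,
where $r \ge 2$. Then $K(k; A_{1}, \dots, A_{r})$ is the direct sum of a finite
group and a divisible group.
\end{Thm}

The main case is that of three or more factors with wild ramification. For
instance, when $p = 2$, Theorem \ref{thm: curves} applies to every product of
genus one curves whose $j$-invariants have absolute value at least $1$. Already
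for quadratic twists of one Tate curve, the wild inertia group of the least
possible $E / k$ can have order $2^{r}$.

Both theorems follow from the finiteness of the cokernel of the norm map from
$E$ to $k$. This cokernel is generated by symbols
$\{a_{1}, \dots, a_{r}\}_{L}$, where $L$ runs over all finite extensions of
$k$. Each $L$ contributes a group of bounded order, by a variant of the norm
computations of Mazur \cite{Maz72} and Lubin and Rosen \cite{LR78}. The problem
is to compare the contributions of different fields. The projection formula,
used as in \cite{RS00}, does this for some of the symbols. For the others, we
compare two ramified Kummer extensions $M(b^{1/p})$ and $M(b'^{1/p})$ by means
of the curve
\[
    y^{p} = b + b' w^{q},
\]
where $q$ is a large power of $p$. The function $w$ has one zero and one pole,
with the two given fields as residue fields. We show that the symbols extend
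locally over the Berkovich space of this curve, and that local extensions
suffice for a reciprocity law. No regular model of $X$ is used.

The ordinarity hypothesis is essential to our method. We do not prove the
conjecture for curves whose Jacobians are not potentially ordinary, nor for
general varieties.


\section{Formulation of the finiteness theorem}
\label{sec: formulation}

By a \emph{potentially ordinary group} we mean a commutative $k$-group scheme
$A$ that is an extension of a constant free abelian group of finite rank by a
semi-abelian variety $A^{0}$ whose abelian quotient is potentially ordinary.
We write $\Nm$ for the norm (or trace) maps on points of such groups.

Let $A_{1}, \dots, A_{r}$ be potentially ordinary groups and $V$ an abelian
group. A \emph{system of symbols} with values in $V$ consists of multi-additive
maps
\[
    A_{1}(L) \times \dots \times A_{r}(L) \to V,
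    \qquad
    a = (a_{1}, \dots, a_{r}) \mapsto \{a\}_{L} = \{a_{1}, \dots, a_{r}\}_{L},
\]
one for each finite extension $L / k$, with the following properties.
\begin{enumerate}
\item[(S1)]
Let $L \hookrightarrow L'$ be a $k$-embedding, $a_{j}' \in A_{j}(L')$, and
$a_{i} \in A_{i}(L)$ for $i \ne j$. Then
\[
    \{a_{1}, \dots, a_{j}', \dots, a_{r}\}_{L'}
    =
    \{a_{1}, \dots, \Nm_{L' / L} a_{j}', \dots, a_{r}\}_{L}.
\]
\item[(S2)]
Let $C$ be a smooth projective curve over $k$, not necessarily geometrically
connected, and $s \colon U \to \prod A_{i}$ a morphism from a dense open subset
of $C$. Then there is a homomorphism $\Pic(C) \to V$ that sends every closed
point $z$ of $U$ to $\{s(z)\}_{k(z)}$.
\end{enumerate}
By (S1), we have $\{a\}_{L'} = [L' : L] \{a\}_{L}$ if $a$ is defined over $L$.
Hence, for a finite extension $k' / k$,
\begin{equation} \label{eq: base change}
    [k' : k] \{a\}_{L} = \sum_{L'} \{a\}_{L'},
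\end{equation}
where $L'$ runs over the factors of $L \otimes_{k} k'$.

\begin{Thm} \label{thm: main}
Let $V$ be an $\F_{p}$-vector space spanned by a system of symbols. Assume that
there is a finite Galois extension $E / k$ such that all symbols over
extensions of $E$ vanish. Then $V$ is finite.
\end{Thm}

The proof occupies Sections \ref{sec: formulation}--\ref{sec: mod p two}.
Theorems \ref{thm: curves} and \ref{thm: Somekawa} are deduced in Section
\ref{sec: general case}.

We first normalize $k$ and $E$. Let $A$ be a potentially ordinary group. By
Raynaud's uniformization theorem \cite[\S 4.2]{Ray94}, there is an exact
sequence of $k$-analytic groups
\[
    0 \to Y \to G^{\an} \to (A^{0})^{\an} \to 0,
\]
where $Y$ is an \'etale lattice and $G$ is an extension of an abelian variety
$B$ with potentially good reduction by a torus $T$. By hypothesis, the
potential reduction of $B$ is ordinary. We say that $E$ \emph{splits} $A$ if
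$Y$ and $T$ are split over $E$, the variety $B_{E}$ has good reduction, and
every component of $A$ has an $E$-point.

In Theorem \ref{thm: main} we may enlarge $E$, so we assume that it splits all
the $A_{i}$ and contains $\mu_{p}$. By \eqref{eq: base change}, we may also
replace $k$ by an extension $k'$ of degree prime to $p$, and $E$ by $E k'$.
We do this first with the fixed field of a Sylow $p$-subgroup of $\Gal(E / k)$,
and then with an unramified extension of large degree prime to $p$. Thus, until
the end of Section \ref{sec: mod p two}, we assume that
\begin{equation} \label{eq: normalization}
    [E : k] = p^{m},
    \qquad
    \mu_{p} \subset k,
    \qquad
    \dim_{\F_{p}} k^{\times} / p \ge 3 m + 2.
\end{equation}

All algebraic extensions of $k$ are taken inside a fixed algebraic closure.
Let $k^{\ur}$ be the maximal unramified extension and set $\Omega = E k^{\ur}$.
For a finite extension $L / k$, set
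\[
    \Gamma_{L} = \Gal(L E / L),
    \qquad
    L_{0} = L \cap \Omega.
\]
We call a finite extension $L' / L$ \emph{admissible} if it is linearly
disjoint from $L \Omega / L$, or equivalently if $L_{0}' = L_{0}$. In this case
$\Gamma_{L'} = \Gamma_{L}$, and $L' E / L E$ is totally ramified of degree
$[L' : L]$. The extension $L / L_{0}$ is always admissible. A tower is
admissible if and only if each of its steps is.

\begin{Prop} \label{prop: admissible}
Let $L / k$ be a finite extension.
\begin{enumerate}
\item \label{item: kernel}
The kernel of $L^{\times} / p \to (L \Omega)^{\times} / p$ has dimension at
most $m + 1$. In particular, $L$ has an admissible extension of degree $p$.
\item \label{item: subspace}
There is a subspace $S \subset k^{\times} / p$ such that $L(S^{1/p}) / L$ is
admissible and $[L_{0}(S^{1/p}) : L_{0}] = p^{m}$.
\end{enumerate}
\end{Prop}

\begin{proof}
The group $\Gal(L \Omega / L)$ is an extension of $\widehat{\Z}$ by a group of
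order dividing $p^{m}$, so it is topologically generated by $m + 1$ elements.
Kummer theory gives the bound in \eqref{item: kernel}. The second assertion
follows because $\dim L^{\times} / p = [L : \Q_{p}] + 2 > m + 1$.

Let $S_{1} \subset S_{2}$ be the kernels of the maps from $k^{\times} / p$ to
$L^{\times} / p$ and to $(L \Omega)^{\times} / p$. Let $S'$ be the sum of
$S_{1}$ and a complement of $S_{2}$. It has codimension at most $m + 1$ by
\eqref{item: kernel}. By \eqref{item: kernel} for $k$ and by
\eqref{eq: normalization}, some subspace $S \subset S'$ of dimension $m$
injects into $\Omega^{\times} / p$. Since $S \cap S_{2} = S \cap S_{1}$, it has
the required properties.
\end{proof}


\section{The multiplicative part and its cohomology}

Let $A$ be a potentially ordinary group split by $E$. The inverse image in
$G_{E}^{\an}$ of the kernel of reduction on $B_{E}^{\an}$ is a Galois stable
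open subgroup. It therefore defines an open subgroup $G^{+} \subset G^{\an}$.
We have an \'etale homomorphism
\[
    \iota \colon G^{+} \to A^{\an}.
\]
For a finite extension $M / k$ and $i \in \Z$, consider the Tate cohomology
group
\[
    \mathsf{H}^{i}(M) = \widehat{H}^{i}(\Gamma_{M}, G^{+}(M E)).
\]
It is killed by $p^{m}$.

We say that a non-zero element $a$ of a valued field is \emph{nearly a $p$-th
power} if $|a / c^{p} - 1| < 1$ for some non-zero element $c$ of the field. For
a prime element $\pi$ of a $p$-adic field, the validity of this condition in a
given valued extension field does not depend on the choice of $\pi$, because
the residue field is perfect.

\begin{Prop} \label{prop: Tate cohomology}
Let $M / k$ be a finite extension and set $N = M E$.
\begin{enumerate}
\item \label{item: bounded}
For each $i$, the order of $\mathsf{H}^{i}(M)$ is finite and bounded
independently of $M$.
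\item \label{item: norm}
If $L / M$ is admissible, then the norm map
$\mathsf{H}^{i}(L) \to \mathsf{H}^{i}(M)$ is bijective. Under this
identification, the map $\mathsf{H}^{i}(M) \to \mathsf{H}^{i}(L)$ induced by
the inclusion is multiplication by $[L : M]$.
\item \label{item: near root}
Let $F$ be a complete valued extension field of $M$ and set
$R = F \otimes_{M} N$. Assume that a prime element of $N$ is nearly a $p$-th
power in every factor of $R$. Then the map
$\mathsf{H}^{i}(M) \to \widehat{H}^{i}(\Gamma_{M}, G^{+}(R))$ vanishes on the
elements killed by $p$.
\end{enumerate}
\end{Prop}

\begin{proof}
We use a Tate--Nakayama argument with twisted coefficients. Write
$\Gamma = \Gamma_{M}$. Let $\kappa$ be the residue field of $N$ and
$\breve{N}$ the completion of $N^{\ur}$. Let $W \subset \Gal(N^{\ur} / M)$ be
the group of elements acting on the residue field by an integral power of
Frobenius, regarded as a discrete group. Let $I \subset W$ be the inertia group
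and $\varphi \in W$ the Frobenius of $N^{\ur} / N$. Then $I$ is a finite
$p$-group, $W / I \cong \Z$ and $W / \langle \varphi \rangle = \Gamma$.

Let $\widehat{G}$ be the formal group of the semi-abelian model of $G_{N}$ over
$\Order_{N}$. By ordinarity it is of multiplicative type. Hence over
$\Order_{\breve{N}}$ we have
$\widehat{G} = \Lambda \otimes_{\Z_{p}} \widehat{\mathbf{G}}_{m}$, where
$\Lambda = \Hom(\widehat{\mathbf{G}}_{m}, \widehat{G})$ is a finite free
$\Z_{p}$-module with an action of $W$. It contains $X_{*}(T) \otimes \Z_{p}$.
The eigenvalues of $\varphi$ on the quotient are, up to inversion, the unit
roots of Frobenius of the reduction of $B_{N}$. None of them equals $1$, by
Weil's theorem. Thus $\Lambda^{\varphi} = X_{*}(T) \otimes \Z_{p}$.

Let $F$ be any complete valued extension field of $M$. Give
$R = F \otimes_{M} N$ the spectral norm. Set
$\breve{R} = R \widehat{\otimes}_{N} \breve{N}$, and let $U$ be the
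$\Z_{p}$-module of those $u \in \breve{R}$ with $|u - 1| < 1$. Then
$\widehat{G}(\breve{R}) = \Lambda \otimes_{\Z_{p}} U$. The exact sequence
\[
    0 \to \Order_{N} \to \Order_{\breve{N}}
    \xrightarrow{\varphi - 1} \Order_{\breve{N}} \to 0
\]
splits as a sequence of complete $\Order_{N}$-modules. Consequently
$\breve{R}^{\varphi} = R$, and every $x \in \breve{R}$ has the form
$(\varphi - 1) x'$ with $|x'| \le |x|$. Successive approximation in
coordinates on $\widehat{G}$ over $\Order_{N}$ shows that $\varphi - 1$ is
surjective on $\widehat{G}(\breve{R})$, with kernel $\widehat{G}(R)$.

Suppose that $g \in R^{\times}$ satisfies $|g| < 1$ and $\gamma g / g \in U$
for all $\gamma \in \Gamma$. Define a $W$-module
\[
    \mathbf{M}(F, g) = \Z_{p} \times U,
    \qquad
    \gamma(n, u) = \bigl( n, (\gamma g / g)^{n} \, \gamma u \bigr).
\]
We think of $(n, u)$ as $g^{n} u$. Let $D(F, g) \subset G^{+}(R)$ be the
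subgroup generated by $\widehat{G}(R)$ and the elements $\lambda(g)$ for
$\lambda \in X_{*}(T)$. It is $\Gamma$-stable and isomorphic as a group to
$X_{*}(T) \times \widehat{G}(R)$. Consider the complex of $\Gamma$-modules
\[
    \mathbf{C}(F, g)
    =
    \mathrm{R}\Gamma \bigl(
        \langle \varphi \rangle, \Lambda \otimes_{\Z_{p}} \mathbf{M}(F, g)
    \bigr).
\]
By the last two paragraphs, its cohomology in degree $1$ is the module of
coinvariants $\Lambda_{\varphi}$, and its cohomology in degree $0$ contains
$D(F, g)$ with quotient $X_{*}(T) \otimes (\Z_{p} / \Z)$. This quotient is
uniquely $p$-divisible, so it has no Tate cohomology. The truncation triangle
of $\mathbf{C}(F, g)$ therefore gives maps
\[
    d_{F, g} \colon
    \widehat{H}^{i - 2}(\Gamma, \Lambda_{\varphi})
    \to \widehat{H}^{i}(\Gamma, D(F, g))
    \to \widehat{H}^{i}(\Gamma, G^{+}(R)).
\]

Take $F = M$. Since $H^{1}(\Gamma, \kappa^{\times}) = 0$, we can take for $g$ a
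prime element $\pi$ of $N$. We claim that $d_{M, \pi}$ is bijective. The
quotient $G^{+}(N) / D(M, \pi) \cong X_{*}(T) \otimes \kappa^{\times}$ has
order prime to $p$, so it suffices to show that $\mathbf{C}(M, \pi)$ has no
Tate cohomology. The $I$-module $\breve{N}^{\times}$ is cohomologically trivial
\cite[Chapter X, \S 7]{Ser79}. Both $\breve{N}^{\times}$ and
$\mathbf{M}(M, \pi)$ contain $\pi^{\Z} U$ with uniquely $p$-divisible quotient.
Hence $\mathbf{M}(M, \pi)$ is cohomologically trivial for $I$. It therefore has
projective dimension at most one over $\Z_{p}[I]$, and so does its tensor
product with the lattice $\Lambda$. As $W / I \cong \Z$, every subgroup of $W$
has zero cohomology in degrees $\ge 2$ with coefficients in this tensor
product. Thus $H^{n}(\Gamma', \mathbf{C}(M, \pi)) = 0$ for all $n \ge 2$ and
all subgroups $\Gamma' \subset \Gamma$. The usual criterion for cohomological
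triviality \cite[Chapter IX]{Ser79} proves the claim, and
\eqref{item: bounded} follows.

For \eqref{item: norm}, choose a prime element $\pi'$ of $L E$ as above and
take $\pi = \Nm_{L E / N} \pi'$. The group $W$ and the module $\Lambda$ are the
same for $L$ and for $M$. The map $(n, u) \mapsto (n, \Nm u)$ from
$\mathbf{M}(L, \pi')$ to $\mathbf{M}(M, \pi)$ is compatible with the norm on
$G^{+}$ and induces the identity on $\Lambda_{\varphi}$. Hence
$\Nm \circ\, d_{L, \pi'} = d_{M, \pi}$. Both $d_{L, \pi'}$ and $d_{M, \pi}$ are
bijective, so the norm is bijective. The inclusion followed by the norm is
multiplication by $[L : M]$.

For \eqref{item: near root}, choose $g \in R^{\times}$ with
$\pi / g^{p} \in U$. Then $(\gamma g / g)^{p} \in U$. Since the residue
characteristic is $p$, this gives $\gamma g / g \in U$. The map
\[
    \mathbf{M}(M, \pi) \to \mathbf{M}(F, g),
    \qquad
    (n, u) \mapsto \bigl( p n, (\pi / g^{p})^{n} u \bigr)
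\]
is $W$-equivariant. It is compatible with the inclusion
$D(M, \pi) \subset D(F, g)$ and induces multiplication by $p$ on
$\Lambda_{\varphi}$. So the map in \eqref{item: near root} sends
$d_{M, \pi}(x)$ to $d_{F, g}(p x)$. If $p$ kills $d_{M, \pi}(x)$, then
$p x = 0$.
\end{proof}

For a finite extension $L / k$, define
\begin{gather*}
    P(L) = \iota(G^{+}(L)) \subset A(L),
    \qquad
    Q(L) = A(L) / \Nm_{L E / L} A(L E),
    \\
    \Psi(L) = H^{0} \bigl( \Gamma_{L}, [G^{+}(L E) \to A(L E)] \bigr),
\end{gather*}
where the complex is placed in degrees $-1$ and $0$. By Shapiro's lemma, we may
use $\Gamma_{k}$ and $L \otimes_{k} E$ in place of $\Gamma_{L}$ and $L E$, so
these groups are functorial in $L$. There is a functorial exact sequence
\begin{equation} \label{eq: Psi}
    0 \to P(L) \to A(L) \to \Psi(L) \xrightarrow{\delta} \mathsf{H}^{1}(L).
\end{equation}
For $\psi \in \Psi(M)$ and a finite extension $L / M$, a \emph{lift of $\psi$
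over $L$} is a point of $A(L)$ with the same image in $\Psi(L)$ as $\psi$.

\begin{Prop} \label{prop: Psi} \mbox{}
\begin{enumerate}
\item \label{item: Q}
The order of $Q(L)$ is finite and bounded independently of $L$.
\item \label{item: lifts}
If $L / M$ is admissible, then $\Psi(M) \to \Psi(L)$ is bijective, and
$\psi \in \Psi(M)$ has a lift over $L$ if and only if
$[L : M] \, \delta(\psi) = 0$.
\item \label{item: torsor}
Let $\psi \in \Psi(M)$ satisfy $p \, \delta(\psi) = 0$. There is an \'etale
morphism of $M$-analytic spaces $\mathscr{D} \to A_{M}^{\an}$ with the
following two properties. For every finite extension $L / M$, the points of
$\mathscr{D}(L)$ map to lifts of $\psi$. For every $F$ as in Proposition
\ref{prop: Tate cohomology} \eqref{item: near root}, the set $\mathscr{D}(F)$
is non-empty.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $N$ be a finite extension of $E$ with residue field $\kappa$, and let
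$\overline{B}$ be the reduction of $B_{E}$. Since $Y$ and $T$ are split, the
maps $G(N) \to A^{0}(N)$ and $G(N) \to B(N)$ are surjective. Hence the map
$G^{+}(N) \to A(N)$ has kernel $Y \cap G^{+}$, and its cokernel is an extension
of $A / A^{0}$ by the cokernel of $Y \to \overline{B}(\kappa)$. The numbers of
generators of these groups are bounded independently of $N$. Together with
Proposition \ref{prop: Tate cohomology} \eqref{item: bounded}, this proves
\eqref{item: Q}. The kernel and the cokernel do not change under a totally
ramified extension of $N$. Together with \eqref{eq: Psi} and Proposition
\ref{prop: Tate cohomology} \eqref{item: norm}, this proves
\eqref{item: lifts}.

For \eqref{item: torsor}, set $N = M E$. Represent $\psi$ by a point
$a \in A(N)$ and a $1$-cocycle $(c_{\gamma})$ of $\Gamma_{M}$ in $G^{+}(N)$
with $\gamma a - a = \iota(c_{\gamma})$. The class of the cocycle is
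$\pm \delta(\psi)$. Let $\mathscr{D}$ be the corresponding torsor under
$G^{+}$. It is an open subspace of the analytification of a torsor under
$G_{M}$, and
\[
    \mathscr{D}(F)
    =
    \{ x \in G^{+}(F \otimes_{M} N) \mid
       \gamma x - x = c_{\gamma} \text{ for all } \gamma \}.
\]
The map $x \mapsto a - \iota(x)$ is \'etale, is defined over $M$, and has the
first property. The second is Proposition \ref{prop: Tate cohomology}
\eqref{item: near root}.
\end{proof}


\section{Local nature of reciprocity on curves}

Let $M$ be a $p$-adic field and $C$ a connected smooth projective curve over
$M$. Let $C^{\an}$ be its Berkovich space \cite{Ber90}. We identify the closed
points of $C$ with the rigid points of $C^{\an}$, and write $\HH(\eta)$ for the
completed residue field at $\eta \in C^{\an}$. Functions on closed points are
extended linearly to divisors.

\begin{Prop} \label{prop: local reciprocity}
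Let $\phi$ be a function on the closed points of $C$ with values in an
$\F_{p}$-vector space $V$. Assume that every point of $C^{\an}$ has an open
neighborhood $U$ for which there exist a smooth projective $M$-curve $C'$, an
open immersion $j \colon U \to (C')^{\an}$ and a homomorphism
$\phi' \colon \Pic(C') \to V$ such that $\phi(z) = \phi'(j(z))$ for all rigid
points $z \in U$. Then $\phi(\divisor h) = 0$ for all $h \in M(C)^{\times}$.
\end{Prop}

\begin{proof}
Call an open subset $O \subset C^{\an}$ \emph{small} if its closure lies in
some $U$ as in the statement and its boundary $\partial O$ is a finite set of
non-rigid points. Every point has a small open neighborhood, for example the
interior of a sufficiently small affinoid neighborhood.

Let $O$ be small, and suppose that $f \in M(C)^{\times}$ is a $p$-th power in
$\HH(\xi)$ for every $\xi \in \partial O$. We claim that
\begin{equation} \label{eq: small}
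    \phi \bigl( (\divisor f)|_{O} \bigr) = 0.
\end{equation}
The local ring at such a point $\xi$ is a henselian field of characteristic
zero with completion $\HH(\xi)$. Hence $f = e^{p}$ for an invertible analytic
function $e$ on an open neighborhood $O' \subset U$ of $\partial O$. Regard $U$
as an open subset of $(C')^{\an}$. The open sets $O \cup O'$ and
$((C')^{\an} \setminus O) \cup O'$ cover $(C')^{\an}$ and meet in $O'$. Glue
the trivial line bundles on them by $e$. The $p$-th power of the resulting
bundle is the bundle attached to the divisor $\pm (\divisor f)|_{O}$. By GAGA
\cite[\S 3.4]{Ber90}, the class of this divisor lies in $p \Pic(C')$. This
proves \eqref{eq: small}.

Cover $C^{\an}$ by small open sets $O_{1}, \dots, O_{n}$ and set
$\Xi = \bigcup_{i} \partial O_{i}$. The sets
$O_{i}^{*} = O_{i} \setminus \bigcup_{l < i} \overline{O_{l}}$ are small, have
boundary in $\Xi$, and partition the set of rigid points. For $\xi \in \Xi$,
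choose a small open neighborhood $W_{\xi}$ of $\xi$. Distinct non-rigid points
define inequivalent absolute values on $M(C)$. By weak approximation, there is
$h_{\xi} \in M(C)^{\times}$ such that $h / h_{\xi}$ is a $p$-th power in
$\HH(\xi)$ and $h_{\xi}$ is a $p$-th power at all the other points of
$\Xi \cup \partial W_{\xi}$. Applying \eqref{eq: small} to $W_{\xi}$ and to the
sets $O_{i}^{*} \setminus \overline{W_{\xi}}$, we get
$\phi(\divisor h_{\xi}) = 0$. Finally, $h / \prod_{\xi} h_{\xi}$ is a $p$-th
power at every point of $\Xi$. Applying \eqref{eq: small} to the sets
$O_{i}^{*}$, we see that $\phi$ kills its divisor too.
\end{proof}


\section{Curves joining two Kummer extensions}

In this section, $N / M$ is a finite extension of $p$-adic fields containing
$\mu_{p}$, and $\pi$ is a prime element of $N$. We fix $b, b' \in M^{\times}$
such that $N(b^{1/p})$ and $N(b'^{1/p})$ are totally ramified of degree $p$
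over $N$. In both of these fields, $\pi$ is nearly a $p$-th power.

Set $\varepsilon = |p|^{p / (p - 1)}$. In a complete valued extension field of
$N$, an element $u$ with $|u - 1| < \varepsilon$ is a $p$-th power. An element
$u \in N$ with $|u - 1| \le \varepsilon$ is a $p$-th power in $N^{\ur}$. Since
$N$ is discretely valued, there is $\varepsilon_{0}$ with
$\varepsilon < \varepsilon_{0} \le 1$ such that
\begin{equation} \label{eq: distance}
    |b / c^{p} - 1| \ge \varepsilon_{0}
    \quad \text{and} \quad
    |b' / c^{p} - 1| \ge \varepsilon_{0}
    \qquad \text{for all } c \in N^{\times}.
\end{equation}

The next proof uses successive approximation by $p$-th powers, a procedure
familiar from the elimination of wild ramification \cite{Epp73}.

\begin{Prop} \label{prop: Gauss}
Give the field $K = N(w^{1 / p^{\infty}})$ the Gauss norm
$|\sum \alpha_{j} w^{j}| = \max |\alpha_{j}| \rho^{j}$ of any radius
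$\rho > 0$. Then $\pi$ is nearly a $p$-th power in every valued extension field
$K'$ of $K$ in which $f = b + b' w$ is a $p$-th power.
\end{Prop}

\begin{proof}
\emph{Step 1.}
Let $\gr K$ be the graded field associated with the absolute value, and write
$\tilde{a}$ for the leading term of $a \in K^{\times}$. Then $a$ is nearly a
$p$-th power if and only if $\tilde{a}$ is a $p$-th power. The ring $\gr K$ is
the homogeneous fraction ring of
$\kappa[\tilde{\pi}, \tilde{w}^{1 / p^{\infty}}]$, where $\kappa$ is the
residue field of $N$. Hence $1, \tilde{\pi}, \dots, \tilde{\pi}^{p - 1}$ is a
basis of $\gr K$ over $(\gr K)^{p}$. As $p$ is prime, any homogeneous element
outside $(\gr K)^{p}$ generates $\gr K$ over $(\gr K)^{p}$. It is therefore
enough to find an element of $K^{\times}$ that is nearly a $p$-th power in $K'$
but not in $K$.

\emph{Step 2. For all $h \in K^{\times}$ we have
$|f / h^{p} - 1| \ge \varepsilon_{0}$.}
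Suppose that this fails for $h \in N(v)$, where $v$ is a $p$-power root of $w$.
The Gauss norm is continuous in $\rho$, so we may assume that no positive
integral power of $\rho$ lies in $|N^{\times}|$. Since $f = w (b' + b w^{-1})$
and $w$ is a $p$-th power, we may assume by symmetry that $|b'| \rho < |b|$.
Factor $h$ into irreducible polynomials and separate them according to whether
their roots have absolute value greater or less than $|v|$. This gives
\[
    f / h^{p} = (b / c^{p}) \, v^{n} (1 + u_{+}) (1 + u_{-}),
\]
where $c \in N^{\times}$, $n \in \Z$, and $u_{+}$ and $u_{-}$ are convergent
series of norm less than $1$ in positive and in negative powers of $v$,
respectively. Since $|f / h^{p} - 1| < 1$, we have $n = 0$ and
$|b / c^{p} - 1| < 1$. Expanding the product, we obtain
\[
    |f / h^{p} - 1| = \max \bigl( |b / c^{p} - 1|, |u_{+}|, |u_{-}| \bigr).
\]
This contradicts \eqref{eq: distance}.

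\emph{Step 3. For $a \in K^{\times}$, there is $c \in K$ with $|c|^{p} \le |a|$
such that either $|a - c^{p}| \le |p a|$ or $a - c^{p}$ is not nearly a $p$-th
power in $K$.}
After multiplying by a $p$-th power, we may assume that $a$ is a finite sum
$\sum \alpha_{j} w^{j}$. Expand each $\alpha_{j}$ in powers of $\pi$ with
Teichm\"uller coefficients, and group the exponents of $\pi$ by their classes
modulo $p$. Since the $p$-th power map is additive modulo $p$, we obtain
$c_{0}, \dots, c_{p - 1} \in K$ with
\[
    |\pi^{i} c_{i}^{p}| \le |a|,
    \qquad
    \Bigl| a - \sum_{i = 0}^{p - 1} \pi^{i} c_{i}^{p} \Bigr| \le |p a|.
\]
By the description of $\gr K$ in Step 1, the sum of the terms with $i \ge 1$ is
either zero or not nearly a $p$-th power. So $c = c_{0}$ works.

\emph{Step 4.}
If $f$ is not nearly a $p$-th power in $K$, we are done by Step 1. Otherwise
write $f = h^{p} (1 + a)$ with $|a| < 1$. By Step 2,
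$|a| \ge \varepsilon_{0}$. Take $c$ as in Step 3 and write
$1 + a = (1 + c)^{p} (1 + a')$. Then
\[
    \bigl| (1 + c)^{p} a' - (a - c^{p}) \bigr| \le |p| \, |a|^{1/p}.
\]
Hence either $|a'| \le |p| \, |a|^{1/p}$, or $a'$ is not nearly a $p$-th power
in $K$. In the first case, repeat the construction with $a'$ in place of $a$.
The iterates of $t \mapsto |p| \, t^{1/p}$ converge to
$\varepsilon < \varepsilon_{0}$, so by Step 2 the first case occurs only
finitely often. We reach an expression $f = h^{p} (1 + a)$ in which
$\varepsilon < |a| < 1$ and $a$ is not nearly a $p$-th power in $K$.

In $K'$ we can write $1 + a = (1 + z)^{p}$. The inequality $|a| > \varepsilon$
forces $|z| > |p|^{1 / (p - 1)}$, and then $|a - z^{p}| \le |p z| < |z|^{p}$.
Thus $a$ is nearly a $p$-th power in $K'$, and Step 1 applies.
\end{proof}

\begin{Prop} \label{prop: curve}
There exist a connected smooth projective curve $C$ over $M$ and closed points
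$x, x' \in C$, with residue fields $M(b^{1/p})$ and $M(b'^{1/p})$, such that
$x - x'$ is a principal divisor and $\pi$ is nearly a $p$-th power in
$\HH(\eta)$ for every $\eta \in C_{N}^{\an}$.
\end{Prop}

\begin{proof}
Multiplying $b'$ by a $p$-th power, we may assume that
$|b' / b| < \varepsilon$. For $q = p, p^{2}, \dots$, let $C_{q}$ be the smooth
projective model of the curve
\[
    y^{p} = b + b' w_{q}^{q}.
\]
The morphism $w_{q} \colon C_{q} \to \mathbf{P}^{1}_{M}$ is \'etale over $0$
and $\infty$, and its fibers there are the spectra of $M(b^{1/p})$ and
$M(b'^{1/p})$. So $\divisor(w_{q}) = x - x'$ has the required form.

The curves $C_{q}$ form a tower with $w_{p q}^{p} = w_{q}$. Write
$w = w_{q}^{q}$. Let $Z_{q} \subset (C_{q})_{N}^{\an}$ be the set of points at
which $\pi$ is not nearly a $p$-th power. It is closed, because the local ring
at a point $\eta$ has dense image in $\HH(\eta)$. Hence it is compact. The set
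$Z_{p q}$ maps into $Z_{q}$. Suppose that no $Z_{q}$ is empty. Then there is a
compatible sequence of points $\eta_{q} \in Z_{q}$, and $\pi$ is not nearly a
$p$-th power in the valued field $K' = \bigcup_{q} \HH(\eta_{q})$. We derive a
contradiction.

If $w$ has a pole at $\eta_{q}$, then $K'$ contains $N(b'^{1/p})$. If
$|w| \le 1$ in $K'$, then $1 + b' w / b$ is a $p$-th power, so $K'$ contains
$N(b^{1/p})$. Both are impossible. Hence $1 < |w| < \infty$.

If the leading term $\tilde{w} \in \gr K'$ is transcendental over $\gr N$, then
$K'$ induces a Gauss norm on $N(w^{1 / p^{\infty}})$. This contradicts
Proposition \ref{prop: Gauss}. So $\tilde{w}$ is algebraic over $\gr N$. Every
non-zero element algebraic over a finite field is a root of unity, and hence
$\tilde{w}^{l} = \tilde{\pi}^{n}$ for some integers $l \ge 1$ and $n$. We have
$n \ne 0$ since $|w| > 1$. Write $n = p^{s} n'$ with $p \nmid n'$ and take
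$q = p^{s + 1}$. In $\gr K'$, which has characteristic $p$, the $p^{s}$-th
roots are unique. So $\tilde{w}_{q}^{\, p l} = \tilde{\pi}^{n'}$. Thus
$\tilde{\pi}$ is a $p$-th power, which is again a contradiction.

Hence $Z_{q}$ is empty for some $q$, and we take $C = C_{q}$.
\end{proof}


\section{Mod $p$ case I: bounded ramification and the multiplicative part}

We return to the situation of Theorem \ref{thm: main}, with the normalization
\eqref{eq: normalization}. We write $P_{i}$, $Q_{i}$ and $\Psi_{i}$ for the
groups attached to $A_{i}$. By (S1), the symbol $\{a_{1}, \dots, a_{r}\}_{L}$
depends only on the classes of the $a_{i}$ in $Q_{i}(L) / p$. In particular,
the symbols over any one field span a finite subspace of $V$.

Let $E'$ be the compositum of $E$ and $k((k^{\times})^{1/p})$. It is a finite
Galois extension of $k$. Let $V_{0} \subset V$ be the span of the symbols over
all finite extensions of $k$ contained in $E' k^{\ur}$.

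\begin{Prop} \label{prop: bounded ramification}
The space $V_{0}$ is finite.
\end{Prop}

\begin{proof}
There are only finitely many fields between $k^{\ur}$ and $E' k^{\ur}$. Fix one
of them, say $\Theta$. It suffices to treat the finite extensions $L / k$ with
$L k^{\ur} = \Theta$.

For such an $L$, let $A_{i}^{\mathrm{c}}(L) \subset A_{i}(L)$ be the group of
integral points of the identity component of the N\'eron lft-model of
$A_{i}^{0}$ over $\Order_{L}$ \cite[Chapter 10]{BLR90}. These models commute
with unramified base change. The group
$\Phi_{i} = A_{i}(\Theta) / A_{i}^{\mathrm{c}}(\Theta)$ is finitely generated,
since the component group of the N\'eron lft-model is \cite[\S 3]{HN10}. The
direct limit $Q_{i}(\Theta)$ of the groups $Q_{i}(L)$ is finite by Proposition
\ref{prop: Psi} \eqref{item: Q}. Set $E_{1} = E'' \cap \Theta$, where $E''$ is
a finite unramified extension of $E'$. Then $E_{1} k^{\ur} = \Theta$. Choose
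$E''$ so large that $A_{i}(E_{1})$ surjects onto $\Phi_{i}$ and onto
$Q_{i}(\Theta)$ for all $i$. Let $V_{1}$ be the finite subspace spanned by the
symbols over $E_{1}$.

First consider a symbol $\{a_{1}, \dots, a_{r}\}_{L}$ in which some entry, say
$a_{1}$, lies in $A_{1}^{\mathrm{c}}(L)$. There are a finite extension $L'$ of
$L E_{1}$ in $\Theta$ and points $b_{i} \in A_{i}(E_{1})$ such that
$a_{i} = b_{i}$ in $Q_{i}(L')$ for $i \ge 2$. Since $L' / L$ is unramified,
Lang's theorem and Hensel's lemma give $a_{1} = \Nm_{L' / L} a_{1}'$ for some
$a_{1}'$. Hence
\[
    \{a_{1}, \dots, a_{r}\}_{L}
    = \{a_{1}', b_{2}, \dots, b_{r}\}_{L'}
    = \{\Nm_{L' / E_{1}} a_{1}', b_{2}, \dots, b_{r}\}_{E_{1}}
    \in V_{1}.
\]
So modulo $V_{1}$, a symbol over $L$ depends only on $L$ and on the images of
its entries in the groups $\Phi_{i}$.

The absolute Galois group of $L$ preserves $E''$ and $\Theta$, hence also
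$E_{1}$. Thus $E_{1}$ is Galois over $k_{1} = L \cap E_{1}$, with group
$\Delta = \Gal(L E_{1} / L)$. There are finitely many possibilities for
$k_{1}$, and we fix one. The image of $A_{i}(L)$ in $\Phi_{i}$ lies in the
finitely generated group $\Phi_{i}^{\Delta}$. We will prove the following
assertion for every $c \in \prod \Phi_{i}^{\Delta}$.
\begin{quote}
There are a smooth curve $C$ over $k_{1}$ and a morphism
$C \to \prod A_{i}$ such that, for all but finitely many of the fields $L$
under consideration, some point of $C(L)$ has image $c$ in $\prod \Phi_{i}$.
\end{quote}
By (S2), the symbols of all points of $C$ lie in the image of
$\Pic(\overline{C}) / p$, where $\overline{C}$ is the smooth completion of $C$.
This group is finite by Mattuck's theorem \cite{Mat55}. Letting $c$ run through
the tuples of chosen generators of the groups $\Phi_{i}^{\Delta}$ and using
multi-additivity, we see that the assertion implies the proposition.

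To prove the assertion, translate the product of the identity components of the
N\'eron models over $\Order_{E_{1}}$ by an $E_{1}$-point representing $c$. We
obtain a smooth $\Order_{E_{1}}$-scheme $\mathcal{X}$ with geometrically
irreducible special fiber, whose $\Order_{\Theta}$-points form the coset $c$.
Since $c$ is invariant, $\Delta$ acts semilinearly on $\mathcal{X}$. Let
$\Delta$ act on the affine space $\mathbf{A}^{\Delta}$ by permuting the
coordinates. Then $\mathcal{X} \times \mathbf{A}^{\Delta}$ has a
$\Delta$-stable affine open subscheme $\mathcal{U}$, with non-empty special
fiber $U$, on which $\Delta$ acts freely.

The Bertini theorems over finite fields for smoothness \cite{Poo04} and for
geometric irreducibility of inverse images \cite{CP16} give a smooth curve in
$U / \Delta$ whose inverse image $Z \subset U$ is geometrically irreducible
over the residue field of $E_{1}$. Lift local equations of this curve to
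$\mathcal{U} / \Delta$. After shrinking, we obtain a $\Delta$-stable smooth
relative curve $\mathcal{Z} \subset \mathcal{U}$ over $\Order_{E_{1}}$ whose
special fiber is dense in $Z$. Its generic fiber descends to a curve $C$ over
$k_{1}$ with a morphism to $\prod A_{i}$.

The extension $L E_{1} / L$ is unramified with group $\Delta$. So
$\mathcal{Z} \otimes_{\Order_{E_{1}}} \Order_{L E_{1}}$ descends to a smooth
model of $C_{L}$ over $\Order_{L}$. The special fiber of this model is a
geometrically irreducible curve whose genus and number of geometric points at
infinity do not depend on $L$. By the Weil bound, it has a rational point once
the residue field of $L$ is large enough. This excludes only finitely many
$L \subset \Theta$. By Hensel's lemma, the point lifts to the required point of
$C(L)$.
\end{proof}

\begin{Prop} \label{prop: multiplicative entries}
For every finite extension $L / k$, a symbol over $L$ with an entry in some
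$P_{i}(L)$ belongs to $V_{0}$.
\end{Prop}

\begin{proof}
By Proposition \ref{prop: Tate cohomology} \eqref{item: norm}, if $L' / L$ is
admissible, then every element of $P_{i}(L)$ has the same class in $Q_{i}(L)$
as the norm of an element of $P_{i}(L')$. If moreover $p$ divides $[L' : L]$,
then $P_{i}(L)$ maps to zero in $Q_{i}(L') / p$. Take an admissible extension
of degree $p$ (Proposition \ref{prop: admissible} \eqref{item: kernel}) and
apply (S1). We find that a symbol with two entries in the subgroups $P_{i}(L)$
is zero.

Now suppose that $a_{1} \in P_{1}(L)$. Choose $S$ as in Proposition
\ref{prop: admissible} \eqref{item: subspace}, and set $L' = L(S^{1/p})$ and
$M = L_{0}(S^{1/p})$. The extensions $L' / M$ and $M / L_{0}$ are admissible,
and the second has degree $p^{m}$. By Proposition \ref{prop: Psi}
\eqref{item: lifts}, the map $A_{i}(M) \to \Psi_{i}(M) = \Psi_{i}(L')$ is
surjective. Hence there are $b_{i} \in A_{i}(M)$ with
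$a_{i} - b_{i} \in P_{i}(L')$. Choose $a_{1}' \in P_{1}(L')$ whose norm equals
$a_{1}$ in $Q_{1}(L)$. By the first paragraph,
\begin{align*}
    \{a_{1}, \dots, a_{r}\}_{L}
    & = \{a_{1}', a_{2}, \dots, a_{r}\}_{L'}
      = \{a_{1}', b_{2}, \dots, b_{r}\}_{L'}
    \\
    & = \{\Nm_{L' / M} a_{1}', b_{2}, \dots, b_{r}\}_{M}.
\end{align*}
This lies in $V_{0}$, since $M \subset E' k^{\ur}$.
\end{proof}


\section{Mod $p$ case II: exchanging ramified extensions}
\label{sec: mod p two}

We now show that $V = V_{0}$. Let $A = \prod A_{i}$ and $\Psi = \prod \Psi_{i}$.
Suppose that $\psi \in \Psi(M)$ has a lift $a$ over a finite extension $L / M$.
By \eqref{eq: Psi} and Proposition \ref{prop: multiplicative entries}, the
class of $\{a\}_{L}$ in $V / V_{0}$ does not depend on the lift. We denote it
by $[\psi]_{L}$. For a finite extension $L' / L$, we have
\begin{equation} \label{eq: degree}
    [\psi]_{L'} = [L' : L] \, [\psi]_{L}.
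\end{equation}

\begin{Prop} \label{prop: exchange}
Let $L / M$ and $L' / M$ be admissible cyclic extensions of degree $p$. If
$\psi \in \Psi(M)$ has a lift over $L$, then it has a lift over $L'$, and
$[\psi]_{L} = [\psi]_{L'}$.
\end{Prop}

\begin{proof}
By Proposition \ref{prop: Psi} \eqref{item: lifts}, we have
$p \, \delta(\psi) = 0$, and $\psi$ has a lift over $L'$. Write
$L = M(b^{1/p})$ and $L' = M(b'^{1/p})$. By admissibility, Proposition
\ref{prop: curve} applies with $N = M E$. Let $C$, $x$ and $x'$ be as in that
proposition, and let $\mathscr{D} \to A_{M}^{\an}$ be as in Proposition
\ref{prop: Psi} \eqref{item: torsor}. For $\eta \in C^{\an}$, the factors of
$\HH(\eta) \otimes_{M} N$ are the completed residue fields of the points of
$C_{N}^{\an}$ over $\eta$. Therefore
\begin{equation} \label{eq: local points}
    \mathscr{D}(\HH(\eta)) \ne \emptyset
    \qquad \text{for all } \eta \in C^{\an}.
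\end{equation}
In particular, $\phi(z) = [\psi]_{M(z)}$ is defined for every closed point $z$
of $C$. We check that $\phi$ satisfies the hypothesis of Proposition
\ref{prop: local reciprocity}.

Let $\eta \in C^{\an}$ and $F = \HH(\eta)$. Suppose first that $\eta$ is not
rigid. The image of $\mathscr{D}(F)$ in $A(F)$ is open, because
$\mathscr{D} \to A_{M}^{\an}$ is \'etale, and it is non-empty by
\eqref{eq: local points}. The algebraic closure $F'$ of $M(C)$ in $F$ is
henselian and dense in $F$. As $A$ is smooth, $A(F')$ is dense in $A(F)$. Hence
there are a finite covering $C' \to C$ by a smooth projective curve, a point
$\eta' \in (C')^{\an}$ over $\eta$ with $\HH(\eta') = F$, and a rational map
$s \colon C' \dashrightarrow A$ such that $s(\eta')$ lifts to $\mathscr{D}(F)$.
If $\eta$ is rigid, the same holds with $C' = C_{F}$ and a constant map $s$.

In both cases $C' \to C$ is \'etale at $\eta'$. An \'etale morphism of analytic
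spaces is a local isomorphism at any point where the extension of completed
residue fields is trivial \cite[Theorem 3.4.1]{Ber93}. Apply this to
$(C')^{\an} \to C^{\an}$ and to the pullback of $\mathscr{D} \to A_{M}^{\an}$
by $s$. We obtain an open neighborhood $U$ of $\eta$ and an open immersion
$j \colon U \to (C')^{\an}$ such that $s \circ j$ is defined on $U$ and factors
through $\mathscr{D}$. For a rigid point $z \in U$, the point $s(j(z))$ is a
lift of $\psi$ over $M(z)$, so its symbol represents $\phi(z)$. Property (S2)
for $s$ gives the required homomorphism $\Pic(C') \to V / V_{0}$.

Since $x - x'$ is principal, Proposition \ref{prop: local reciprocity} gives
$\phi(x) = \phi(x')$.
\end{proof}

\begin{Prop} \label{prop: equality}
We have $V = V_{0}$. In particular, Theorem \ref{thm: main} holds.
\end{Prop}

\begin{proof}
Consider a symbol $\{a\}_{L}$. Apply \eqref{eq: base change} with $k'$ the
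fixed field of a Sylow $p$-subgroup in a Galois closure of $L / k$. This
reduces us to the case where $L$ contains an extension $k' / k$ of degree prime
to $p$ and is contained in a Galois $p$-extension of $k'$. Set $K = L_{0}$ and
$K' = K k'$. The extension $K' / K$ is tamely ramified. It is also totally
ramified, being admissible. So its degree is prime to $p$. Write
$[L : K'] = p^{n}$.

Let $\psi \in \Psi(K) = \Psi(L)$ be the image of $a$, and let $p^{t}$ be the
order of $\delta(\psi) \in \mathsf{H}^{1}(K)$. Then $t \le m$. By Proposition
\ref{prop: Psi} \eqref{item: lifts}, $\psi$ has a lift over an admissible
extension of $K$ exactly when its degree is divisible by $p^{t}$. Hence
$n \ge t$. If $n > t$, then $\psi$ has a lift over a subfield of $L$ of degree
$p^{t}$ over $K'$, and $[\psi]_{L} = 0$ by \eqref{eq: degree}.

Assume that $n = t$. For $0 \le s \le t$, we construct an admissible extension
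$L^{(s)} / K'$ of degree $p^{t}$, contained in a Galois $p$-extension of $K'$,
and a subspace $S_{s} \subset k^{\times} / p$ of dimension $s$, such that
\[
    K'(S_{s}^{1/p}) \subset L^{(s)},
    \qquad
    [K'(S_{s}^{1/p}) : K'] = p^{s},
    \qquad
    [\psi]_{L^{(s)}} = [\psi]_{L}.
\]
Start with $L^{(0)} = L$ and $S_{0} = 0$. If $s < t$, choose a field $M$ between
$K'(S_{s}^{1/p})$ and $L^{(s)}$ such that $L^{(s)} / M$ is cyclic of degree
$p$. The $p$-part of $[M \Omega : \Omega]$ is $p^{t - 1}$. So by Proposition
\ref{prop: admissible} \eqref{item: kernel}, the kernel of
$k^{\times} / p \to (M \Omega)^{\times} / p$ has dimension at most
$(m + 1) + (t - 1) \le 2 m$. By \eqref{eq: normalization}, there is
$b' \in k^{\times}$ outside this kernel. Set $L^{(s + 1)} = M(b'^{1/p})$, and
let $S_{s + 1}$ be spanned by $S_{s}$ and $b'$. The extension
$L^{(s + 1)} / M$ is admissible, and Proposition \ref{prop: exchange} gives
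$[\psi]_{L^{(s + 1)}} = [\psi]_{L^{(s)}}$. This completes the construction.

Comparing degrees, we have $L^{(t)} = K'(S_{t}^{1/p})$. Its subfield
$K(S_{t}^{1/p})$ is admissible of degree $p^{t}$ over $K$, so $\psi$ has a lift
over it. This subfield lies in $E' k^{\ur}$, so the symbol of the lift lies in
$V_{0}$. By \eqref{eq: degree}, $[\psi]_{L} = [\psi]_{L^{(t)}} = 0$. Hence
$V = V_{0}$, which is finite by Proposition \ref{prop: bounded ramification}.
\end{proof}


\section{General case}
\label{sec: general case}

We drop the normalization \eqref{eq: normalization}. We use two known results,
valid over any finite extension of $\Q_{p}$.
\begin{enumerate}
\item[(a)]
For a smooth projective variety $X$ and a prime $\ell \ne p$, the group
$\CH_{0}(X) / \ell$ is finite (\cite{SS10} together with Gabber's alterations;
see \cite[\S 3]{CT11}).
\item[(b)]
The Somekawa group of two or more abelian varieties with split semi-ordinary
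reduction is the direct sum of a finite group and a divisible group. So is
$F^{2}(X)$, if $X$ is a product of curves with rational points whose Jacobians
have split semi-ordinary reduction \cite[Theorems 1.1 and 4.5]{RS00}.
\end{enumerate}

\begin{Prop} \label{prop: norm cokernel}
Let $X$ be as in Theorem \ref{thm: curves} and $A_{1}, \dots, A_{r}$ as in
Theorem \ref{thm: Somekawa}. For every finite Galois extension $E / k$, the
norm maps
\[
    \CH_{0}(X_{E}) \to \CH_{0}(X),
    \qquad
    K(E; A_{1}, \dots, A_{r}) \to K(k; A_{1}, \dots, A_{r})
\]
have finite cokernels.
\end{Prop}

\begin{proof}
Both cokernels are killed by $[E : k]$, so it suffices to show that they are
finite modulo each prime $\ell$.

The Somekawa group of abelian varieties is, by definition, the universal group
with a system of symbols. By (S2), it is a quotient of
$\CH_{0}(\prod A_{i})$. So (a) settles the case $\ell \ne p$ for both groups.
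Theorem \ref{thm: main} settles the case $\ell = p$ for the Somekawa group.

To apply Theorem \ref{thm: main} to $\CH_{0}(X)$, we construct a system of
symbols generating this group. Choose a closed point $z_{i} \in C_{i}$. Let
$J_{i}$ be the group scheme of line bundles on $C_{i}$ with a trivialization
along $z_{i}$ \cite[\S 8.1]{BLR90}. It is an extension of the Picard scheme of
$C_{i}$ by a torus, hence a potentially ordinary group. The forgetful map
$J_{i}(L) \to \Pic(C_{i, L})$ is surjective. It commutes with norms, as one
checks over an algebraic closure. For $a_{i} \in J_{i}(L)$, define
$\{a_{1}, \dots, a_{r}\}_{L}$ to be the pushforward to $X$ of the exterior
product of the corresponding divisor classes. These symbols generate
$\CH_{0}(X)$, and (S1) is the projection formula. A morphism
$U \to \prod J_{i}$ as in (S2) gives line bundles on $U \times C_{i}$. Extend
them to $C \times C_{i}$ and pull them back to $C \times X$. The product of
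their first Chern classes is a correspondence that induces the required map
$\Pic(C) \to \CH_{0}(X)$. Symbols over extensions of $E$ are norms from
$X_{E}$, so Theorem \ref{thm: main} applies to the cokernel modulo $p$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm: curves} and \ref{thm: Somekawa}]
Choose a finite Galois extension $E / k$, with group $\Gamma$, over which the
given abelian varieties and Jacobians have split semi-ordinary reduction and
the given curves have rational points. An abelian group is the direct sum of a
finite group and a divisible group if and only if it has a divisible subgroup
of finite index. So Theorem \ref{thm: Somekawa} follows from (b) and
Proposition \ref{prop: norm cokernel}.

For Theorem \ref{thm: curves}, set $H = \CH_{0}(X_{E}) / F^{2}(X_{E})$. This is
an extension of $\Z$ by the group of $E$-points of the product of the
Jacobians. By Mattuck's theorem, $H / n$ and $\widehat{H}^{-1}(\Gamma, H)$ are
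finite. Hence $\CH_{0}(X_{E}) / n$ is finite by (b), and $\CH_{0}(X) / n$ is
finite by Proposition \ref{prop: norm cokernel}.

Let $Z \subset \CH_{0}(X_{E})$ be the inverse image of $F^{2}(X)$ under the
norm. By Proposition \ref{prop: norm cokernel}, the norm of $Z$ has finite
index in $F^{2}(X)$. The image of $Z$ in $H$ is killed by
$\sum_{\gamma \in \Gamma} \gamma$. As $\widehat{H}^{-1}(\Gamma, H)$ is finite,
the subgroup
\[
    F^{2}(X_{E}) + \sum_{\gamma \in \Gamma} (\gamma - 1) \CH_{0}(X_{E})
\]
has finite index in $Z$. The norm kills the second summand. Therefore the norm
of $F^{2}(X_{E})$ has finite index in $F^{2}(X)$, and the theorem follows
from (b).
\end{proof}


\end{document}
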